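# Symmetric laws of large numbers without amenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orbanz's symmetric law of large numbers recovers the ergodic component of an invariant random structure by averaging one realization uniformly over finite sets of transformations. It assumes that the group is amenable. We remove this assumption. Every locally compact second countable group has an increasing exhaustion by compact sets whose uniform averages satisfy the pointwise ergodic theorem in $L^1$, for all probability-preserving actions. Moreover, every countably infinite group can be enumerated, without repetitions, so that Birkhoff's theorem holds along all initial segments. This holds in $L\log L$ for every group, and in $L^1$ whenever the group has arbitrarily large abelian subgroups.

## 1. Introduction

Throughout, "lcsc" means locally compact second countable. An *action* is a measurable, measure-preserving action on a standard probability space $(X,\mu)$. We write $\mathcal E$ for conditional expectation onto the invariant functions.

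### Previous results

The main law of large numbers in [O, Theorem 5] concerns the averages
$$\mathbb F_nf(x)=\frac1{|A_n|}\sum_{g\in A_n}f(gx),\tag{1}$$
where $(A_n)$ is a tempered Følner sequence in a countable amenable group. It gives $\mathbb F_nf\to\mathcal Ef$ almost surely for $f\in L^1$, and it allows $f$ to vary with $n$. It rests on the theorem of Lindenstrauss [Li], which solved the problem of finding an $L^1$ pointwise ergodic sequence of sets in every amenable lcsc group. The best related results are as follows.

* **Amenable groups.** Austern and Orbanz [AO] treat amenable lcsc groups and add central limit theorems. Chakraborty, Xia and Zacharias [CXZ] dominate suitable Følner averages by averages of one Markov operator. Bikram, Kundu, Hariharan and Saha [BKHS] show that every Reiter sequence has an $L^1$ pointwise ergodic subsequence. On $\mathbb Z$, LaVictoire [La] obtains such a subsequence under a weaker, Fourier-analytic hypothesis.
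* **Growth.** Tempered Følner sequences must grow superexponentially in the lamplighter group [Li] and in every amenable group of infinite abelian rank [H].
* **General groups, with weights.** Cesàro means of convolution powers converge in the pointwise $L^1$ sense on any group, by the Hopf–Dunford–Schwartz theorem [K]. Bowen and Nevo [BN] give another general construction of weights. These are not uniform averages over sets.
* **Special non-amenable groups.** Uniform averages have been treated in classes with additional structure, such as connected groups, algebraic groups and free groups; see [Ne]. In free groups, averages over even spheres converge almost everywhere for $f\in L^p$, $p>1$ [NS], and for $f\in L\log L$ [Bu]. Tao [T] showed that both spheres and balls fail in $L^1$.

### New results

**Theorem A.** *Let $G$ be any lcsc group, with right Haar measure $m_r$. There are compact sets $A_1\subset A_2\subset\cdots$ of positive measure, with union $G$, such that for every action and every $f\in L^1$,*
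$$\mathbb F_nf(x):=\frac1{m_r(A_n)}\int_{A_n}f(gx)\,dm_r(g)\longrightarrow\mathcal Ef(x)$$
*almost everywhere and in $L^1$. Moreover, with an absolute constant $C$,*
$$\mu\{\sup_n|\mathbb F_nf|>\lambda\}\le C\|f\|_1/\lambda\qquad(\lambda>0).\tag{2}$$

For countable $G$ the sets are finite and the averages are exactly (1). In that case we can also let the sets grow by one element at a time.

**Theorem B.** *Every countably infinite group $G$ has an enumeration $g_1,g_2,\ldots$, listing each element exactly once, such that for every action and every $f\in L^1$,*
$$\frac1N\sum_{i=1}^Nf(g_ix)\longrightarrow\mathcal Ef(x)\tag{3}$$
*in $L^1$, and the following hold.*

*(a) The convergence (3) holds almost everywhere if $\int|f|\log^+|f|<\infty$.*

*(b) Suppose there is no finite bound on the orders of the abelian subgroups of $G$. Then (3) holds almost everywhere for every $f\in L^1$, and these averages satisfy (2).*

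*(c) If $G$ is amenable, the sets $\{g_1,\dots,g_N\}$ can also be made a left Følner sequence.*

Part (b) covers every group with an element of infinite order, every group of unbounded exponent, and the finitary symmetric group. For example, free groups satisfy Birkhoff's theorem in $L^1$ along a suitable enumeration. The lamplighter group has an $L^1$ pointwise ergodic Følner sequence with $|A_N|=N$.

The proof of Theorem A also gives a subsequence principle. Let $\|\cdot\|_*$ denote the norm of the full group $C^*$-algebra, and write $\nu f(x)=\sum_g\nu(g)f(g^{-1}x)$.

**Theorem C.** *Let $(\nu_k)$ be probability measures on a countable group $\Gamma$ with*
$$\|\nu_k-\nu_k*\delta_s\|_*\to0\quad\text{for every }s\in\Gamma.\tag{4}$$
*There is a subsequence along which $\nu_kf\to\mathcal Ef$ almost everywhere and in $L^1$, for every action and every $f\in L^1$. This subsequence satisfies (2).*

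For $\Gamma=\mathbb Z$, this is the convergence theorem of [La]. Reiter sequences satisfy (4) in the larger $\ell^1$ norm and exist only in amenable groups. We show that every countable group has *uniform* measures satisfying (4).

To my knowledge, Theorems A and C are new for general non-amenable groups, and Theorem B is new even for general amenable groups. Section 8 deduces the symmetric law of large numbers for every countable group.

Our sets are constructed, and we make no claim about prescribed families such as balls. We also leave open whether (b) holds when the abelian subgroups have bounded order, as in Tarski monsters. Theorems A and B(a) do apply to those groups.

## 2. Notation and standard tools

Let $\Gamma$ be a countable group. We write elements of $\ell^1(\Gamma)$ as $a=\sum a(g)g$ and multiply them by convolution. Put $a^*=\sum\overline{a(g)}g^{-1}$. The uniform probability measure on a finite set $F$ is $u_F$.

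In an action, put $(af)(x)=\sum a(g)f(g^{-1}x)$, so that $(ab)f=a(bf)$. We work with this convention and invert the sets at the end. Functions on $X$ are real-valued.

Define $\|a\|_*=\sup_\pi\|\pi(a)\|$, where $\pi$ ranges over all unitary representations. This norm is submultiplicative, $\|a\|_*\le\|a\|_1$, and $\|af\|_2\le\|a\|_*\|f\|_2$ in every action.

We use three classical results.

* **Hopf's inequality** [K]. For a probability measure $p$ on $\Gamma$ and $f\ge0$,
$$\mu\Big\{\sup_N\frac1N\sum_{j<N}p^jf>\lambda\Big\}\le\|f\|_1/\lambda.$$
* **Doob's inequality.** The same bound holds for $\sup_k\mathbb E[f\mid\mathcal F_k]$ when the $\sigma$-algebras $\mathcal F_k$ decrease.
* **Neumann's lemma** [Neu]. A group is not a finite union of cosets of subgroups of infinite index.

Fix a symmetric probability measure $p$ on $\Gamma$ with full support, and put $\Delta=1-p$. For $\tau\ge0$, define the probability measure
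$$r_\tau=(1+\tau\Delta)^{-1}=\frac1{1+\tau}\sum_{j\ge0}\Big(\frac\tau{1+\tau}\Big)^jp^j .$$
The coefficients are nonincreasing, so $r_\tau$ is a convex combination of Cesàro means of the powers of $p$. Hence
$$\mu\{\sup_\tau r_\tau f>1\}\le\|f\|_1\qquad(f\ge0).\tag{5}$$

In a unitary representation, $\langle\Delta\eta,\eta\rangle=\frac12\sum_sp(s)\|(1-s)\eta\|^2$. Take $\eta=r_\tau\xi$ and use $t/(1+\tau t)^2\le1/(4\tau)$ for $t\ge0$. The spectral theorem, together with taking adjoints, gives
$$\|(1-s)r_\tau\|_*=\|r_\tau(1-s)\|_*\le(2p(s)\tau)^{-1/2}\qquad(\tau>0).\tag{6}$$

Finally, $1-r_\tau=\sum_sr_\tau(s)(1-s)$. By dominated convergence, (4) therefore implies
$$\|\nu_k(1-r_\tau)\|_*\to0\quad\text{for each fixed }\tau.\tag{7}$$

## 3. Replacing weights by sets

The following recursion is a variant of the Rudin–Shapiro construction [Ru]. For a countably infinite group, read the lemma with $G=\Gamma$ and $U=\{1\}$.

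**Lemma 1.** *Let $\Gamma$ be a countable dense subgroup of a noncompact lcsc group $G$, and let $U$ be a compact neighbourhood of $1$. Let $\nu$ be a probability measure on $\Gamma$ and let $\varepsilon>0$. There are arbitrarily large finite sets $F\subset\Gamma$ such that the sets $gU$, $g\in F$, are pairwise disjoint and*
$$\|u_F-\beta\nu\|_*\le\varepsilon$$
*for some probability measure $\beta$ on $\Gamma$.*

*Proof.* By approximation in $\ell^1$, we may assume $\nu=\frac1q\sum_{j\in\mathbb Z/q}c_j$, where the $c_j\in\Gamma$ need not be distinct. For $j\in\mathbb Z/q$, start with $P_0(j)=Q_0(j)=\{c_j\}$ and define
$$P_{k+1}(j)=P_k(j)\cup\gamma_kQ_k(j),\qquad Q_{k+1}(j)=P_k(j)\cup\gamma_kQ_k(j+1).$$
Here $\gamma_k\in\Gamma$ is chosen so that $\gamma_k\bigcup_jQ_k(j)U$ is disjoint from $\bigcup_jP_k(j)U$. This excludes only a compact subset of $G$, so a choice exists. By induction, each $P_k(j)$ and each $Q_k(j)$ has $2^k$ elements, whose translates of $U$ are pairwise disjoint.

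For a $q$-th root of unity $\omega$, put
$$\hat P_k(\omega)=\frac1q\sum_j\omega^{-j}u_{P_k(j)},\qquad \hat Q_k(\omega)=\frac1q\sum_j\omega^{-j}u_{Q_k(j)}.$$
Then
$$\hat P_{k+1}=\tfrac12(\hat P_k+\gamma_k\hat Q_k),\qquad\hat Q_{k+1}=\tfrac12(\hat P_k+\omega\gamma_k\hat Q_k).$$
For $\omega=1$ this gives $\hat P_k(1)=\hat Q_k(1)=\beta_k\nu$, where $\beta_k=\frac{1+\gamma_{k-1}}2\cdots\frac{1+\gamma_0}2$.

Any two vectors $x,y$ in a Hilbert space satisfy
$$\|x+y\|^2+\|x+\omega y\|^2\le(2+|1+\omega|)(\|x\|^2+\|y\|^2).$$
Apply this to $x=\hat P_k\xi$ and $y=\gamma_k\hat Q_k\xi$, where $\xi$ is a unit vector in any unitary representation. By induction,
$$\|\hat P_k(\omega)\|_*^2\le2\Big(\frac{2+|1+\omega|}4\Big)^k.$$
This tends to zero for $\omega\ne1$. Since $u_{P_k(0)}=\sum_\omega\hat P_k(\omega)$, the set $F=P_k(0)$ works for all large $k$. ∎

Apply the lemma with $\nu=r_k$ and $\varepsilon=1/k$. By (6), we obtain sets $\Phi_k\subset\Gamma$, each giving disjoint translates of $U$, such that $|\Phi_k|\to\infty$ and
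$$\|u_{\Phi_k}(1-s)\|_*\le\frac2k+(2p(s)k)^{-1/2}\longrightarrow0\qquad(s\in\Gamma).\tag{8}$$

## 4. The maximal inequality

We first show that the resolvents $r_\tau$ share a convexity property with reverse martingales.

**Lemma 2.** *Let $f\in L^1$, $0\le\sigma<\tau$, $v=r_\sigma f$ and $w=r_\tau f$. For $\lambda\ge0$,*
$$\int_{\{w\le\lambda\}}(v-\lambda)_+\le\int(v-\lambda)_+-\int(w-\lambda)_+.$$

*Proof.* We have $r_\sigma-r_\tau=(\tau-\sigma)\Delta r_\sigma r_\tau$ and $(1+\sigma)\Delta r_\sigma=1-pr_\sigma$. With the probability measure $\kappa=pr_\sigma$, this gives
$$v-w=\frac{\tau-\sigma}{1+\sigma}(w-\kappa w).$$
Let $S=\{w>\lambda\}$. Then
$$\int_S(\kappa w-\lambda)\le\int\kappa\big((w-\lambda)_+\big)=\int_S(w-\lambda).$$
Hence $\int_Sv\ge\int_Sw$, and so $\int_S(v-\lambda)_+\ge\int(w-\lambda)_+$. This is the assertion. ∎

We treat $L^1$ and $L\log L$ together. Let $\psi$ be one of
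$$\psi_0(t)=t,\qquad\psi_1(t)=t+t\log^+t\qquad(t\ge0).$$
Both are convex and increasing, and both satisfy $t\le\psi(t)\le t+t^2$.

For a finite sequence $h_1,\dots,h_M$ in $\Gamma$, define
$$Vf=\max_{1\le t\le M}\frac1t\sum_{i\le t}h_if.$$
Call the sequence *$\psi$-admissible* if
$$\mu\{Vf>48\}\le3\int\psi(f)$$
for every action and every $f\ge0$. A one-term sequence is $\psi_0$-admissible by Markov's inequality. Multiplying all the $h_i$ on the left by one group element preserves admissibility.

The next proposition combines infinitely many admissible sequences into one maximal inequality.

**Proposition 3.** *For each $n\ge1$, let $\nu_n$ be a finitely supported probability measure, and let $(h_{n,i})_{i\le M_n}$ be a $\psi$-admissible sequence with maximal operator $V_n$. Put*
$$K_n=\bigcup_ih_{n,i}\operatorname{supp}\nu_n,\qquad H_nf=V_n|\nu_nf|.$$
*Suppose that $1\le L_1\le L_2\le\cdots$, that $0\le\tau_1<\tau_2<\cdots$ with $\tau_{n+1}\ge4^n$, and that for all $n$,*
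$$L_n\|\nu_n(1-r_{\tau_n})\|_*^2\le2^{-n},\tag{H1}$$
$$|K_n|\le2^{-n}L_{n+1},\tag{H2}$$
$$L_n\sum_{s\in K_n}\|(1-s)r_{\tau_{n+1}}\|_*^2\le2^{-n}.\tag{H3}$$
*Then in every action:*

*(i) $\mu\{\sup_nH_nf>147\}\le6\int\psi(|f|)$.*

*(ii) If $f=(1-s)\phi$ with $s\in\Gamma$ and $\phi\in L^\infty$, then $H_nf\to0$ almost everywhere.*

*Proof.* For (i), we may assume $f\ge0$ and $\int\psi(f)<\infty$. We truncate as in Kolmogorov's proof of the strong law. Set
$$f_n=\min(f,L_n),\qquad v_n=r_{\tau_n}f_n,\qquad w_n=r_{\tau_{n+1}}f_n,$$
and note that $\|f_n\|_2^2\le L_n\|f\|_1$. Define three nonnegative error terms:
$$a_n=f_{n+1}-f_n,\qquad b_n=(v_n-2)_+\mathbf 1_{\{w_n\le2\}},\qquad c_n=(|\nu_n(f_n-v_n)|-1)_+.$$

*Step 1: each of $\sum_n\int\psi(a_n)$, $\sum_n\int\psi(b_n)$ and $\sum_n\int\psi(c_n)$ is at most $\int\psi(f)$.*

For $a_n$, use $\sum_n a_n\le f$ and the superadditivity of $\psi$.

For $c_n$, use $\psi((t-1)_+)\le t^2$ and (H1). These give $\int\psi(c_n)\le2^{-n}\|f\|_1$.

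For $b_n$, fix $u\ge0$. Put $\lambda=u+2$ and $J(\phi)=\int(\phi-\lambda)_+$. Lemma 2 gives
$$\int(b_n-u)_+\le\int_{\{w_n\le\lambda\}}(v_n-\lambda)_+\le J(v_n)-J(w_n).$$
By (H2), $L_n\to\infty$. Let $k$ be the first index with $L_k\ge\lambda$. For $n<k$ the left side vanishes, because $v_n\le L_n$. Jensen's inequality gives $J(v_k)\le J(f_k)$. Since $v_{n+1}=w_n+r_{\tau_{n+1}}a_n$, we also have $J(v_{n+1})-J(w_n)\le\int a_n$. Telescoping yields
$$\sum_n\int(b_n-u)_+\le J(f_k)+\sum_{n\ge k}\int a_n=J(f)\le\int(f-u)_+.$$
The case $u=0$ proves the claim for $\psi_0$. For $\psi_1$, use the identity
$$\psi_1(t)=t+(t-1)_++\int_1^\infty(t-u)_+\frac{du}u.$$

*Step 2: an exceptional set.* Let
$$\Omega=\{\sup_nr_{\tau_n}f>1\}\cup\bigcup_n\bigcup_{s\in K_n}\Big(\{sf>L_{n+1}\}\cup\{|sw_n-w_n|>1\}\Big).$$
Apply (5) to the first set, Markov's inequality and (H2) to the second family, and Chebyshev's inequality and (H3) to the third. This gives $\mu(\Omega)\le3\|f\|_1$.

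*Step 3: a pointwise bound.* Let $x\notin\Omega$ and $s\in K_n$. Then $(sf)(x)=(sf_n)(x)+(sa_n)(x)$. Also $(sw_n)(x)\le w_n(x)+1\le2$, so $(sv_n)(x)\le2+(sb_n)(x)$.

For $h=h_{n,i}$, the measure $h\nu_n$ is supported in $K_n$. Therefore, at $x$,
$$h\nu_nf=h\nu_na_n+h\nu_nv_n+h\nu_n(f_n-v_n)\le3+h(\nu_na_n+\nu_nb_n+c_n).$$
Put $d_n=(\nu_na_n+\nu_nb_n+c_n)/3$. We have shown that $H_nf\le3+3V_nd_n$ outside $\Omega$. Jensen's inequality and Step 1 give $\sum_n\int\psi(d_n)\le\int\psi(f)$. By admissibility,
$$\mu\{\sup_nH_nf>147\}\le\mu(\Omega)+\sum_n\mu\{V_nd_n>48\}\le6\int\psi(f).$$
This proves (i).

For (ii), (H1) and (6) give
$$\|\nu_n(1-s)\|_*\le2\|\nu_n(1-r_{\tau_n})\|_*+\|r_{\tau_n}(1-s)\|_*=O_s(2^{-n/2}).$$
Thus $\sum_n\|\nu_nf\|_2<\infty$. Since $\psi(t)\le t+t^2$, for every $\delta>0$ we have
$$\sum_n\mu\{H_nf>48\delta\}\le3\sum_n\int\psi(|\nu_nf|/\delta)<\infty.$$
The Borel–Cantelli lemma finishes the proof. ∎

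We also record the usual passage from a maximal inequality to convergence.

**Lemma 4.** *Let $(\alpha_N)$ be probability measures on $\Gamma$. Suppose that in a given action*
$$\mu\{\sup_N|\alpha_Nf|>C\}\le C\int\psi(|f|)\quad\text{for all }f\in L^1,$$
*and that $\alpha_N(1-s)\phi\to0$ almost everywhere for all $s\in\Gamma$ and $\phi\in L^\infty$. Then $\alpha_Nf\to\mathcal Ef$ in $L^1$ for every $f\in L^1$, and almost everywhere whenever $\int\psi(|f|)<\infty$.*

*Proof.* Let $\mathcal D$ be the span of the bounded invariant functions and the functions $(1-s)\phi$ with $\phi\in L^\infty$. An $L^2$ function orthogonal to all the latter is invariant, so $\mathcal D$ is dense in $L^2$. Both conclusions hold on $\mathcal D$. Convergence in $L^1$ follows in general because the operators are contractions.

Now let $\int\psi(|f|)<\infty$ and $\delta>0$. By truncation and approximation in $L^2$, there are $f'\in\mathcal D$ with $\int\psi(|f-f'|/\delta)$ arbitrarily small. We have
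$$\limsup_N|\alpha_Nf-\mathcal Ef|\le\sup_N|\alpha_N(f-f')|+|\mathcal E(f-f')|.$$
The right side exceeds $(C+1)\delta$ on a set of measure at most $(C+1)\int\psi(|f-f'|/\delta)$. Hence the left side is at most $(C+1)\delta$ almost everywhere. Let $\delta\to0$. ∎

## 5. Proofs of Theorems C and A

We twice use a perturbation remark. If $\sum_n\|\alpha_n-\alpha_n'\|\le1$ in the total variation norm, then $\sum_n|(\alpha_n-\alpha'_n)f|$ has integral at most $\|f\|_1$. Convergence almost everywhere, convergence in $L^1$, and (2) therefore pass from one sequence to the other, with $C$ replaced by $2C+2$.

**Proof of Theorem C.** By the remark, we may assume the measures are finitely supported. Use $\psi=\psi_0$ and the one-term sequences $h_{n,1}=1$. Start with $L_1=\tau_1=1$.

Given $L_n$ and $\tau_n$, use (7) to choose the $n$-th term of the subsequence so that (H1) holds. Then choose $L_{n+1}\ge L_n$ satisfying (H2). Finally, use (6) to choose $\tau_{n+1}>\max(\tau_n,4^n)$ satisfying (H3).

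None of these choices depends on the action. Proposition 3(i) gives (2) after rescaling $f$. Proposition 3(ii) and Lemma 4 give convergence. ∎

**Proof of Theorem A.** If $G$ is compact, take $A_n=G$. Otherwise choose $\Gamma$ and $U$ as in Lemma 1. Let $m(B)=m_r(B^{-1})$, a left Haar measure. For a compact set $B$ of positive measure, put
$$T_Bf(x)=\frac1{m(B)}\int_Bf(g^{-1}x)\,dm(g).$$
The representation of $G$ on $L^1$ is strongly continuous [Ne, §2.1]. Thus $G$ and $\Gamma$ have the same invariant elements of $L^1$, and the same operator $\mathcal E$. Also $\mathcal ET_U=\mathcal E$.

Apply Theorem C to the measures in (8), and call the resulting sets $F_n$. The translates $gU$, $g\in F_n$, are disjoint, so
$$T_{F_nU}f=u_{F_n}(T_Uf).$$
Hence the operators $T_{F_nU}$ satisfy (2), and $T_{F_nU}f\to\mathcal Ef$ almost everywhere and in $L^1$.

Choose compact sets $E_n$ with union $G$. Put $B_0=\emptyset$ and $B_n=B_{n-1}\cup E_n\cup F_nU$. Since $|F_n|\to\infty$, we may pass recursively to a subsequence so that
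$$m(F_nU)\ge2^{n+1}m(B_{n-1}\cup E_n).$$
The normalized Haar measures on $B_n$ and $F_nU$ then differ by at most $2^{-n}$ in norm. By the perturbation remark, the sets $A_n=B_n^{-1}$ have all the required properties. ∎

## 6. Admissible sequences with disjoint translates

In this section and the next, $G=\Gamma$ is countably infinite. Put $\psi=\psi_1$ if the orders of its abelian subgroups have a finite bound, and $\psi=\psi_0$ otherwise.

**Lemma 5.** *For every finite nonempty $F\subset G$ and every $M\ge1$, there is a $\psi$-admissible sequence $h_1,\dots,h_M$ such that the sets $h_iF$ are pairwise disjoint.*

*Proof.* We distinguish three cases.

*Case 1: there is no finite bound on the orders of elements.* Take a cyclic subgroup, possibly infinite, with more than $M^2|F|^2$ elements. In it, an equation $z^i=a$ with $i\ge1$ has at most $i$ solutions. So some $z$ satisfies $z^i\notin FF^{-1}$ for all $1\le i<M$. Take $h_i=z^{i-1}$. The sets $h_iF$ are disjoint, and Hopf's inequality gives $\psi_0$-admissibility.

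*Case 2: the orders of elements are bounded, but those of abelian subgroups are not.* Then $G$ has arbitrarily large finite abelian subgroups of bounded exponent. So for some prime $\ell$ it contains $(\mathbb Z/\ell)^d$ for arbitrarily large $d$. In this vector space, take a complement $W$ to the span of the elements that lie in $FF^{-1}$. For large $d$ we have $|W|\ge M$. The sets $hF$, $h\in W$, are disjoint.

Write $W$ additively and fix a basis. Let $h_i$ be the vector of base-$\ell$ digits of $i-1$, and put $I_t=\{h_1,\dots,h_t\}$. If $a\ell^k\le t<(a+1)\ell^k$ with $1\le a<\ell$, then
$$|I_t-I_t|\le(2a+1)\ell^k\le3t.$$

We now use the Wiener covering argument. For $\phi\ge0$ on $W$, let $S$ be the set of $y\in W$ such that $\sum_{y-I_t}\phi>t$ for some $t=t(y)\le M$. Go through the sets $y-I_{t(y)}$ in order of decreasing $t(y)$, keeping each one that is disjoint from those already kept. Every $y\in S$ lies in $y'-I_{t(y')}+I_{t(y')}$ for some kept $y'$. Hence $|S|\le3\sum_W\phi$.

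Apply this to $\phi(y)=f(yx)$ and integrate over $x$. The result is $\mu\{Vf>1\}\le3\int f$.

*Case 3: the orders of abelian subgroups are bounded.* Let $Z$ be the normal subgroup of elements with finite conjugacy class. We claim that $Z$ is finite. Otherwise the centralizer of any finite subset of $Z$, having finite index in $G$, would meet $Z$ in an infinite set. We could then choose infinitely many distinct commuting elements, a contradiction.

We choose $\gamma_0,\gamma_1,\ldots$ recursively, and put $B_0=\{1\}$ and $B_{k+1}=B_k\cup B_k\gamma_k$. The choice is similar to that of the switching elements in [FHTV]. We maintain three properties:

1. $B_k$ has $2^k$ elements, which are distinct modulo $Z$.
2. The sets $b^{-1}F$, $b\in B_k$, are pairwise disjoint.
3. The sets $b\gamma_jc^{-1}F$, indexed by $j<k$ and $b,c\in B_j$, are pairwise disjoint.

Suppose they hold for $k$. Preserving properties 1 and 2 excludes only finitely many values of $\gamma_k$. So does making the new sets in property 3 disjoint from the old ones.

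It remains to compare two new sets $b\gamma_kc^{-1}F$ and $b'\gamma_kc'^{-1}F$. If $b=b'$ and $c\ne c'$, they are disjoint by property 2. If $b\ne b'$ and they meet, then
$$\gamma_k^{-1}(b'^{-1}b)\gamma_k\in c'^{-1}FF^{-1}c.$$
This confines $\gamma_k$ to finitely many cosets of the centralizer of $b'^{-1}b$. That centralizer has infinite index by property 1. Single elements are cosets of the trivial subgroup, so Neumann's lemma provides a valid $\gamma_k$.

Put $D_k=B_k\gamma_kB_k^{-1}$, which has $4^k$ elements. List $D_0,D_1,\ldots$ consecutively, and let $h_1,\dots,h_M$ be the first $M$ terms. The sets $h_iF$ are disjoint by property 3.

To prove admissibility, let $f\ge0$, $\rho_k=u_{B_k}u_{B_k}^*$ and $Rf=\sup_k\rho_kf$. Coefficientwise,
$$\rho_{k+1}=u_{B_k}\frac{2+\gamma_k+\gamma_k^{-1}}4u_{B_k}^*\ge\frac14u_{D_k}.$$
If $h_t\in D_k$, then $t\ge4^k/3$, and so
$$\sum_{i\le t}h_if\le\sum_{j\le k}4^{j+1}Rf\le16t\,Rf.$$
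Thus $Vf\le16Rf$.

We bound $Rf$ by Rota's dilation argument [Ro]. Let $x$ have law $\mu$, and let $\omega_0,\omega_1,\ldots$ be independent fair bits, independent of $x$. Put
$$Y_k=(\gamma_0^{\omega_0}\cdots\gamma_{k-1}^{\omega_{k-1}})^{-1}x,\qquad\mathcal F_k=\sigma(Y_k,\omega_k,\omega_{k+1},\ldots).$$
The $\mathcal F_k$ decrease, because $Y_{k+1}=\gamma_k^{-\omega_k}Y_k$. By invariance of $\mu$, the variable $Y_k$ is independent of the sequence $\omega$. Therefore
$$\mathbb E[f(x)\mid\mathcal F_k]=(u_{B_k}^*f)(Y_k).$$
Averaging this over $\omega$, with $x$ fixed, gives $\rho_kf(x)$. Hence $Rf(x)\le\mathbb E[\Theta\mid x]$, where $\Theta=\sup_k\mathbb E[f(x)\mid\mathcal F_k]$.

Doob's inequality, applied to $(f-\lambda)_+$, gives $\mathbb P(\Theta>2\lambda)\le\lambda^{-1}\int(f-\lambda)_+$. Consequently,
$$\mu\{Vf>48\}\le\mu\{Rf>3\}\le\mathbb E(\Theta-2)_+=2\int_1^\infty\mathbb P(\Theta>2\lambda)\,d\lambda\le2\int f\log^+f.$$
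So the sequence is $\psi_1$-admissible. ∎

## 7. Proof of Theorem B

Take the sets $\Phi_k$ from (8). If $G$ is amenable, take a right Følner sequence instead. In both cases the measures $u_{\Phi_k}$ satisfy (4). Fix any reference enumeration of $G$.

**Construction.** We build a list $e_1,e_2,\ldots$ in stages. Start with
$$F_1=F_2=\{1\},\qquad L_1=L_2=1,\qquad\tau_1=\tau_2=0.$$
At the start of stage $n$, these data are known up to index $n+1$. Do the following.

1. Put $M_n=2^n|F_{n+1}|$. By Lemma 5, choose a $\psi$-admissible sequence $(h_{n,i})_{i\le M_n}$ for which the *blocks* $h_{n,i}F_n$ are disjoint. After a left translation, their union $K_n$ avoids all elements already listed.
2. Append these blocks in the order of $i$, listing each block in any order. Then append $z_n$, the first unused element of the reference enumeration. Let $N_n$ be the resulting length of the list.
3. Choose $L_{n+2}\ge\max(L_n,2^n|K_n|)$. By (6), choose $\tau_{n+2}>\max(\tau_n,4^n)$ with
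$$L_n\sum_{s\in K_n}\|(1-s)r_{\tau_{n+2}}\|_*^2\le2^{-n}.$$
4. By (7), choose $F_{n+2}=\Phi_k$ with $k\ge n$ and
$$L_{n+2}\|u_{F_{n+2}}(1-r_{\tau_{n+2}})\|_*^2\le2^{-n-2}.$$

Every element of $G$ is listed exactly once.

The odd stages, after reindexing, satisfy the hypotheses of Proposition 3 with the measures $u_{F_n}$. So do the even stages. For stages 1 and 2, condition (H1) holds because $r_0=1$. Writing $H_nf=V_n|u_{F_n}f|$, we conclude that
$$\mu\{\sup_nH_nf>147\}\le12\int\psi(|f|),\tag{9}$$
and that $H_nf\to0$ almost everywhere when $f=(1-s)\phi$ with $\phi$ bounded.

**Initial segments.** Put $\alpha_N=\frac1N\sum_{i\le N}e_i$ and $N_0=0$. Let $N_{n-1}<N\le N_n$. The first $N$ terms of the list consist of:

* the first $t_j$ blocks of each stage $j\le n$, where $t_j\le M_j$ and $\sum_jt_j|F_j|\le N$;
* possibly a part of the next block of stage $n$;
* the elements $z_j$ with $N_j\le N$.

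By the choice of $M_j$, we have $N_j\ge2^j$ and $|F_n|\le2^{1-n}N$.

**Maximal inequality.** For $f\ge0$, completing the partial block gives
$$\alpha_Nf\le2\sup_jH_jf+\sum_j2^{-j}z_jf.$$
The last sum has integral $\|f\|_1$. Together with (9), this shows that for every $f$,
$$\mu\{\sup_N|\alpha_Nf|>295\}\le13\int\psi(|f|).\tag{10}$$

**Convergence.** For bounded $f$, separating off the partial block and the $z_j$ gives
$$|\alpha_Nf|\le\sum_{j\le n}\frac{t_j|F_j|}NH_jf+\frac{|F_n|+n}N\|f\|_\infty.$$
The last term tends to zero. The weights $t_j|F_j|/N$ sum to at most one, and each tends to zero for fixed $j$. Hence $\alpha_Nf\to0$ almost everywhere whenever $H_jf\to0$ almost everywhere. This applies to $f=(1-s)\phi$ with $\phi$ bounded.

Set $g_i=e_i^{-1}$. Lemma 4 and (10) now give convergence in $L^1$, as well as (a) and (b).

For (c), the same decomposition gives
$$\|\alpha_N(1-s)\|_1\le\sum_{j\le n}\frac{t_j|F_j|}N\|u_{F_j}(1-s)\|_1+2\,\frac{|F_n|+n}N.$$
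This tends to zero when $(F_j)$ is right Følner. The inverse sets $\{g_1,\dots,g_N\}$ are then left Følner. ∎

## 8. The symmetric law of large numbers

**Corollary D.** *Let $G$ be any countable group. Let $(A_n)$ be the sets of Theorem A, or the initial segments in Theorem B(b) when that applies. Let $Y$ be a random element of a Polish space whose law is invariant under a measurable action of $G$, and let $\xi$ be its random ergodic component. If $f_n(Y)\to f(Y)$ almost surely and $\mathbb E\sup_n|f_n(Y)|<\infty$, then*
$$\frac1{|A_n|}\sum_{g\in A_n}f_n(gY)\longrightarrow\xi(f)$$
*almost surely and in $L^1$. In particular, $|A_n|^{-1}\sum_{g\in A_n}\delta_{gY}\to\xi$ weakly, almost surely.*

*Proof.* Take $\mu$ to be the law of $Y$, so that $\xi(f)=\mathcal Ef(Y)$. We use Maker's argument [M]. Put $D_k=\sup_{n\ge k}|f_n-f|$. This function is integrable, so
$$\limsup_n|\mathbb F_n(f_n-f)|\le\lim_n\mathbb F_nD_k=\mathcal ED_k$$
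almost everywhere. By dominated convergence, $\mathcal ED_k\downarrow0$. Also $\|\mathbb F_n(f_n-f)\|_1\le\|f_n-f\|_1\to0$. Since $\mathbb F_nf\to\mathcal Ef$ in both senses, the first claim follows. For the second, use a countable convergence-determining family of bounded continuous functions. ∎

**The domination hypothesis cannot be dropped.** The almost sure assertion of [O, Theorem 5] is printed without it, but fails in that form even for amenable groups. Let $Y=(Y_g)_{g\in G}$ be independent and uniform on $[0,1]$, with the shift action. For any finite sets with $|A_n|\to\infty$, put
$$f_n(y)=|A_n|\,\mathbf 1\{y_1\le1/|A_n|\}.$$
Then $f_n(Y)\to0$ almost surely. But $\mathbb F_nf_n(Y)$ is binomial with parameters $|A_n|$ and $1/|A_n|$, so it converges in law to a Poisson variable of mean one.

**Sampling.** In [O, §7], a structure $y$ is sampled by applying a uniform element of a large finite subgroup and reporting a prefix of the result. This requires the group to be a union of finite groups. For an arbitrary countable group, apply instead a uniform element of $A_n$.

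Apply Corollary D to the countably many prefix indicators. For every ergodic law $P$, it shows that $P$-almost every input has limiting prefix densities, and that the limiting output law is $P$. The same averages, applied to one infinite output, recover $P$ almost surely. Thus one sampler and one unweighted estimator, with sets depending only on the group, serve all ergodic laws.
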